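\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{geometry}
\usepackage{hyperref}

\newcommand{\BB}{\mathcal{B}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\id}{{\rm id}}
\newcommand{\dist}{{\rm dist}}
\newcommand{\eps}{\epsilon}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Response of all orders for deformations of interval maps]{Response of all orders for deformations of nonuniformly expanding interval maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study smooth families $f_t$ of topologically conjugate interval maps with finitely many critical points, discontinuities and Pomeau--Manneville fixed points. The critical orbits may be recurrent. Our main assumption is that the derivatives along these orbits tend to infinity, uniformly in $t$ but at no prescribed rate. We show that the absolutely continuous invariant measure $\mu_t$ has response of all orders: $t\mapsto\int\psi\,d\mu_t$ is $C^k$ for every $k\ge1$ and $\psi\in C^k$. We also give a linear response formula. For smooth multimodal maps, it suffices to assume that $f_0$ is Collet--Eckmann. This proves the differentiability conjectured by Baladi in 2007, which was known under additional assumptions of slow recurrence or holomorphy. The main step is to prove that the conjugacy is $C^\infty$ in $t$.
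\end{abstract}
\maketitle

\section{Introduction}

Let $t\mapsto f_t$ be a smooth family of dynamical systems, each with a physical measure $\mu_t$. One says that \emph{linear response} holds if the averages $\int\psi\,d\mu_t$ of smooth observables are differentiable in $t$. This is the case for mixing uniformly hyperbolic attractors \cite{Ru1}, which are both structurally stable and exponentially mixing. Outside that class, a basic problem is to decide which of these two properties matters.

On the interval, the evidence points to the first. Bifurcations can destroy linear response in exponentially mixing families \cite{B,BS1,BBS}. Slow mixing need not. Baladi and Todd \cite{BT} and Korepanov \cite{Ko} proved linear response for the intermittent maps
\begin{equation}\label{LSV}
T_\alpha(x)=\begin{cases}x(1+2^\alpha x^\alpha)\,,&x\in[0,1/2)\,,\\ 2x-1\,,&x\in[1/2,1]\,,\end{cases}\qquad 0<\alpha<1\,,
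\end{equation}
which mix polynomially but are all topologically conjugate. Their results were extended in \cite{BaS,Le,Et}, in particular to maps with a critical point. In these examples the singular points have finite orbits, so that there is an explicit Markov structure.

One therefore expects linear response, under weak expansion assumptions, along every \emph{deformation}, that is, every smooth family inside a topological class. Baladi \cite[Conjecture A]{B} conjectured this for piecewise expanding and for Collet--Eckmann unimodal maps. The piecewise expanding case was settled in \cite{BS1} (see \cite{BS3} for higher derivatives). For a smooth critical point with infinite orbit we know of three results, all unimodal. Ruelle \cite{Ru2} treated analytic Misiurewicz maps. Baladi and Smania treated holomorphic families of quadratic-like Collet--Eckmann maps \cite{BS2}. They later obtained the first derivative for symmetric quadratic $S$-unimodal maps satisfying topological slow recurrence, which is stronger than the Collet--Eckmann condition \cite{BS4}. They ask in \cite[\S1]{BS4} whether the Collet--Eckmann condition suffices, or even a summability condition, which allows subexponential mixing.

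Theorem~\ref{main} gives response of all orders for deformations with any finite number of critical points, discontinuities and neutral fixed points. The critical orders and the intermittency exponents may vary with $t$, and the critical orbits may accumulate on the critical points and on the neutral points. No growth rate and no slow recurrence are needed. It is enough that $|(f_t^n)'(v)|\to\infty$ at the critical values $v$, uniformly in $t$ (Proposition~\ref{LD}). For smooth multimodal maps, it suffices that the single map $f_0$ be Collet--Eckmann, with no condition on the Schwarzian derivative (Corollary~\ref{CE}). This proves the differentiability statement of Baladi's conjecture and extends it to several critical points and to all derivatives.

The main difficulty is that the conjugacy $h_t$ is a priori only continuous in $t$, and the formal series for its derivative can diverge \cite{BS4}. Our approach is to take as unknowns the lengths $|h_t(I)|$ of \emph{all} intervals $I$. Iteration expresses each length through the distances from the iterates of $I$ to the critical set. When $I$ ends at a critical point, these distances essentially belong to larger scales. The resulting system of inequalities is a contraction for the weight $|I|^{-\eps}$, for every $\eps>0$. This new estimate controls all derivatives of $\log|h_t(I)|$. We then use $h_t$ to carry the transfer operators of an induced map to a fixed space, as was done for piecewise expanding maps in \cite{BS3}. The geometric tools (backward contraction, nice sets, children and bad pullbacks) come from \cite{R,BRSS,PR,RS}. We reprove what we need in the appendices, because we require neutral points, discontinuities and uniform constants.

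\medskip
A few comments on the scope of the result are in order. Some expansion hypothesis is natural, since the existence of an absolutely continuous invariant probability measure (acip) is not a topological invariant \cite{Br}. Outside the Collet--Eckmann case, uniformity in $t$ is an assumption. It is automatic for quadratic-like families (Remark~\ref{qs}), but we do not know whether it always is. Our observables are $C^k$, whereas \cite{BT} allows $L^q$ observables, and also the endpoint $\alpha=0$, for \eqref{LSV}. Finally, our formula involves the resolvent of an induced operator. We do not identify it with a resummation of Ruelle's susceptibility series.

\section{Response for deformations of interval maps}

\subsection{Statement of the main result}

Smooth means $C^\infty$, a prime denotes the derivative in $x$, and $t$ ranges over a compact interval containing $0$. A \emph{deformation} is a family $f_t:[0,1]\to[0,1]$, together with disjoint finite sets $\CC_t\subset(0,1)$ and $\PP_t\subset[0,1]$ whose points move smoothly and never collide, with the following properties.
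\begin{itemize}
\item[(D1)] Away from $\CC_t\cup\PP_t$, the function $f_t(x)$ is smooth in $(t,x)$ and $f_t'\ne0$. Also, $f_t(\{0,1\})\subset\{0,1\}\cap\PP_t$.
\item[(D2)] Each $c\in\CC_t$ has an order $\ell_c(t)\ge1$, and on each side of $c$, for small $u>0$,
$$|f_t(c\pm u)-v(t)|=u^{\ell_c(t)}e^{b(t,u)}\,.$$
The \emph{critical value} $v$ and the function $b$ may depend on the side.
\item[(D3)] Each $p\in\PP_t$ is fixed, and on each side of $p$, for small $u>0$,
$$f_t(p\pm u)=p\pm u\bigl(1+u^{\alpha(t)}e^{b(t,u)}\bigr)\,,$$
where either $0<\alpha(t)<1$ or $\alpha\equiv0$. Here $\alpha$ and $b$ may depend on the side.
\item[(D4)] There are increasing homeomorphisms $h_t$, sending $\CC_0$ to $\CC_t$ and $\PP_0$ to $\PP_t$, with $h_0=\id$ and $h_t\circ f_0=f_t\circ h_t$ off $\CC_0$. The iterated preimages of $\CC_0$ are dense.
\item[(D5)] The Schwarzian derivatives satisfy $S(f_t^n)\le C\,|(f_t^n)'|^2$ for all $n$ and $t$, wherever they are defined.
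\end{itemize}
The functions $v$, $\ell_c$, $\alpha$ and $b$ are smooth, the last one up to $u=0$. Condition (D5) holds if $Sf_t\le0$. In the setting of Corollary~\ref{CE} it is automatic.

For $n\ge1$, an \emph{$n$-cylinder} of $f=f_t$ is a component of the complement of $\bigcup_{j<n}f^{-j}(\CC_t\cup\PP_t\cup\{0,1\})$. The only $0$-cylinder is $[0,1]$. A \emph{pullback of order $n$} of an open interval $B$ is a nonempty set $Z\cap f^{-n}(B)$, where $Z$ is an $n$-cylinder. It is \emph{full} if $f^n$ maps it onto $B$. A pullback of an open set is a pullback of one of its components. For $x$ near $c\in\CC_t$ we set
$$\sigma(x)=|x-c|^{\ell_c}\,,\qquad U_c(\delta)=B(c,\delta^{1/\ell_c})\,,\qquad U(\delta)=\bigcup_cU_c(\delta)\,.$$
Following \cite{R,BRSS}, we call the deformation \emph{uniformly backward contracting} if, for every $\theta>0$, there is $\delta_0>0$ such that for all $t$, all $\delta\le\delta_0$, every critical value $v$ and every pullback $W$ of $U(\delta)$,
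\begin{equation}\label{BC}
\dist(W,v)\le\delta\quad\Longrightarrow\quad|W|\le\theta\delta\,.
\end{equation}

\begin{theorem}[Response of all orders]\label{main}
Let $f_t$ be a uniformly backward contracting deformation such that $\alpha(t)\ell_c(t)<1$ for all exponents $\alpha$, all $c$ and all $t$. Then each $f_t$ has finitely many ergodic acips, and their basins cover almost all of $[0,1]$. If $\mu_0$ is an ergodic acip of $f_0$, then $f_t$ has exactly one ergodic acip $\mu_t$ with support $h_t({\rm supp}\,\mu_0)$, and
$$t\mapsto\int\psi\,d\mu_t\quad\text{is $C^k$, for every $k\ge1$ and $\psi\in C^k[0,1]$.}$$
In addition, $t\mapsto h_t(x)$ is smooth, and for all $k\ge1$, all $\eps>0$ and all intervals $I$,
\begin{equation}\label{key}
\bigl|\partial_t^k\log|h_t(I)|\bigr|\le C_{k,\eps}\,|h_t(I)|^{-\eps}\,.
\end{equation}
\end{theorem}

The proof also gives a linear response formula. Let $F=f_0^\tau:X\to X$ be the induced Markov map of Proposition~\ref{induce} below, restricted to an irreducible component which generates $\mu_0$. Let $\LL$ be its transfer operator and $\rho$ its invariant density, and put $\RR=(\id-\LL)^{-1}\LL$ on functions of zero mean. Set
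$$w=\partial_th_t|_{t=0}\,,\qquad A=\partial_t\log|(f_t^\tau)'\circ h_t|\big|_{t=0}\,,\qquad\Psi=\sum_{j<\tau}\Bigl(\psi-\int\psi\,d\mu_0\Bigr)\circ f_0^j\,.$$
Then, for $\psi\in C^1$,
\begin{equation}\label{LRF}
\partial_t\int\psi\,d\mu_t\Big|_{t=0}=\int\psi'w\,d\mu_0-\frac{\int_X\bigl[\Psi A\rho+\Psi\,\RR(A\rho)+A\,\RR(\Psi\rho)\bigr]\,dx}{\int_X\tau\rho\,dx}\,.
\end{equation}
The function $w$ solves $\partial_tf_t|_{t=0}=w\circ f_0-f_0'w$. By \eqref{key}, it is H\"older with every exponent less than one.

The next two results, proved in Appendix~\ref{uniform}, show when \eqref{BC} holds. For a single smooth map, the first is \cite[Theorem 1]{BRSS}.

\begin{proposition}[Large derivatives]\label{LD}
A deformation is uniformly backward contracting if no orbit of a critical value meets $\CC_t$, and if each critical value $v$ whose orbit avoids $\PP_t$ satisfies
$$\lim_{n\to\infty}\,\inf_t\,|(f_t^n)'(v(t))|=\infty\,.$$
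\end{proposition}

For example, \eqref{LSV} is covered, with $\CC_t=\{1/2\}$, $\ell_c=1$ and $\PP_t=\{0,1\}$.

\begin{corollary}[Collet--Eckmann deformations]\label{CE}
Let $f_t(x)$ be smooth in $(t,x)$, with $f_t(0)=0$, $f_t(1)\in\{0,1\}$ and $f_t((0,1))\subset(0,1)$. Assume that the critical points lie in $(0,1)$, move smoothly and have constant finite orders. Assume that $f_t$ is conjugate to $f_0$ by an increasing homeomorphism matching the critical points. Suppose that all periodic points of $f_0$ are hyperbolic repelling, and that $|(f_0^n)'(v)|$ grows exponentially for each critical value $v$ of $f_0$. Then the conclusions of Theorem~\ref{main} hold for $t$ near $0$, and so does \eqref{LRF}.
\end{corollary}

Unimodal maps with critical value $1$ are covered by Proposition~\ref{LD} and the first step of the proof of the corollary.

\begin{remark}\label{qs}
For unimodal maps, \eqref{BC} at $t=0$ implies \eqref{BC} uniformly whenever the $h_t$ are uniformly quasisymmetric. Indeed, $W$ meets an interval $Y\supset f_t(U(\delta))$ of length $O(\delta)$, and \eqref{BC} for $f_0$ gives $|h_t^{-1}W|=o(|h_t^{-1}Y|)$. By straightening and the rigidity theorem \cite{GS,Ly}, this applies to compact families of real quadratic-like maps. Theorem~\ref{main} thus covers, for instance, quadratic-like deformations of the Fibonacci polynomial \cite{LM}, which has large derivatives but is not Collet--Eckmann.
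\end{remark}

\subsection{Pullbacks and inducing}\label{tools}

We now assume the hypotheses of Theorem~\ref{main}. Any parameter can play the role of $0$, so we may shorten the parameter interval. If $\bar\alpha$ and $\bar\ell$ are the largest exponent and the largest order, we can then fix $\gamma$ with
$$\bar\alpha<\gamma<1/\bar\ell\,.$$
All constants are uniform in $t$, and $o(1)$ tends to zero with the scale $\delta$, uniformly in $t$. When $t$ is fixed we omit it, and we write $x_j=f^j(x)$ and $I_j=f^j(I)$. Put $\Lambda=2+\sup|f_t'|$.

By the implicit function theorem, each iterated preimage of $\CC$ moves smoothly with $t$. These points are dense and $h_t$ is monotone, so $h_t(x)$ is jointly continuous. Hence the lengths of the $n$-cylinders tend to zero uniformly. By compactness it follows that, uniformly in $n$ and $t$,
\begin{equation}\label{small}
\text{if $I$ lies in an $n$-cylinder and $|I_n|$ is small, then $|I|$ is small.}
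\end{equation}

Next, (D5) gives $S(\varphi\circ f^n)\le0$ for $\varphi(x)=e^{ax}$ and a fixed large $a$. So if $g$ is an inverse branch of $f^n$ defined on an interval $B$, then $|(g\circ\varphi^{-1})'|^{-1/2}$ is concave. This yields the Koebe estimates
\begin{equation}\label{koebe}
|g'(y)|\le\frac{C|B|^2}{\dist(y,\partial B)^2}\inf_B|g'|\,,\qquad\Bigl|\frac{g''(y)}{g'(y)}\Bigr|\le\frac{C}{\dist(y,\partial B)}\,.
\end{equation}
It also yields the maximum principle: up to a bounded factor, $|g'|$ first decreases and then increases. We say that $B'$ has \emph{definite space} in $B$ if both components of $B\setminus B'$ are longer than $|B'|/C$. By \eqref{koebe}, inverse branches preserve this property, with a new constant.

The following three propositions are proved in Appendix~\ref{proofs}.

\begin{proposition}[Passage near a fixed point]\label{fixed}
Let $g_t$ be the local inverse of the map $u\mapsto u(1+u^{\alpha}e^{b})$ in (D3). Put $a_m=(1+m)^{-1-1/\alpha}$ if $\alpha>0$, and $a_m=g_t'(0)^m$ if $\alpha\equiv0$. There is $u_0>0$ such that, uniformly for $m\ge0$ and $y$ in a compact subset of $(0,u_0]$, we have $(g_t^m)'(y)\asymp a_m$, and each partial derivative of $\log(g_t^m)'(y)$ in $(t,y)$ is $O(1+|\log a_m|)$.
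\end{proposition}

Note that $\sum_ma_m^{1/2}<\infty$, because $\alpha<1$.

\begin{proposition}[Orbits of intervals]\label{orbits}
Let $\beta,r>0$.
\begin{itemize}
\item[(a)] If $I$ lies in an $n$-cylinder, then $|I|\le C|I_n|^\gamma$.
\item[(b)] If $I$ lies in an $n$-cylinder, then at most $C_{\beta,r}|I|^{-\beta}$ times $j<n$ satisfy $I_j\not\subset B(\PP,r)$.
\item[(c)] Let $K$ be an interval with an endpoint at a critical value. The number of $j\ge0$ such that $K$ lies in a $j$-cylinder and $K_j\subset U(\delta)$ is at most $o(1)(\delta/|K|)^\beta$, where $o(1)$ does not depend on $K$.
\end{itemize}
\end{proposition}

\begin{proposition}[A common inducing scheme]\label{induce}
There are a neighbourhood $V=\bigcup_cV_c$ of $\CC_0$, disjoint intervals $J_i\subset V$, integers $\tau_i\ge1$ and $\eps_0>0$ such that the following holds for $t$ near $0$.
\begin{itemize}
\item[(a)] Almost every orbit of $f_t$ enters $h_tV$, and the $h_tJ_i$ cover almost all of $h_tV$.
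\item[(b)] The map $F_t=f_t^{\tau_i}$ sends $h_tJ_i$ onto a component of $h_tV$, and sends a $\tau_i$-cylinder containing $h_tJ_i$ over a definite neighbourhood of that component. Moreover $|(F_t^n)'|\ge2^n/C$.
\item[(c)] $\sum_i\tau_i|h_tJ_i|^{1-\eps_0}\le C$.
\end{itemize}
\end{proposition}

\subsection{Proof of Theorem~\ref{main}}

Steps 0--2 establish \eqref{key}. Steps 3 and 4 deduce the other claims and \eqref{LRF}.

\begin{proof}[Proof of Theorem~\ref{main}]
{\bf Step 0:} We set up an induction. Let $k\ge0$. Assume that each function $\log|h_tI|$ has bounded weak derivatives of orders $1,\dots,k$, which satisfy \eqref{key} almost everywhere, for all $\eps$. (For $k=0$ nothing is assumed.) Taking $I=[0,x]$, we see that these derivatives of $t\mapsto h_t(x)$ are bounded uniformly in $x$. We shall prove the same statement for $k+1$.

Fix $t$ and a short parameter interval $T\ni t$. For $s\in T$, put $x(s)=h_sh_t^{-1}(x)$ and $I(s)=h_sh_t^{-1}(I)$. Lengths, iterates and $\sigma$ refer to the parameter $t$ unless $s$ is displayed. For a function $u$ on $T$, let $[u]$ be the essential oscillation of $\partial_s^ku$ on $T$. Set
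$$D(I)=\bigl[\,|I(s)|\,\bigr]\,,\qquad\xi(I)=\bigl[\log|I(s)|\bigr]\,,\qquad E=|T|+\sup_x\,[x(s)]<\infty\,.$$
We write $O(|I|^{-0})$ for a quantity which, for each $\eps'>0$, is $O(|I|^{-\eps'})$ once $T$ is short enough.

We shall use the chain rule in the following form. Suppose that the derivatives of orders $1,\dots,k+1$ of $\Phi(s,u_1,u_2)$ are bounded by $B$ on a box containing the relevant values. Suppose that the derivatives of orders $1,\dots,k$ of $u_1(s)$ and $u_2(s)$ are bounded by $P\ge1$. Then
\begin{equation}\label{chain}
[\Phi(s,u_1,u_2)]\le\sum_i\sup|\partial_{u_i}\Phi|\cdot[u_i]+CBP^{k+1}|T|\,.
\end{equation}
For $k=0$ this is the mean value theorem. For $k\ge1$, the $k$th derivative equals $\sum\partial_{u_i}\Phi\cdot\partial^k_su_i$ plus a Lipschitz function, and the coefficients $\partial_{u_i}\Phi$ are Lipschitz in $s$.

Call $I$ \emph{steady} if $1/2\le|I(s)|/|I|\le2$ on $T$. For steady $I$, \eqref{chain} gives
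\begin{equation}\label{convert}
\xi(I)\le2\frac{D(I)}{|I|}+|T|\,O(|I|^{-0})\,,\qquad\frac{D(I)}{|I|}\le2\xi(I)+|T|\,O(|I|^{-0})\,.
\end{equation}
If $k=0$, then $I$ is steady as soon as $D(I)\le|I|/2$ or $\xi(I)\le1/2$. If $k\ge1$, the functions $|I(s)|^{\eps'}$ are uniformly Lipschitz for each $\eps'>0$. In that case every interval longer than a fixed power of $|T|$ is steady when $T$ is short.

Fix a small $\eps>0$, and a small scale $\delta_*$ to be chosen in Step 2. For $x$ near $c\in\CC$, let $\langle x\rangle$ be the open interval between $c$ and $x$, and put $q(x)=D(\langle x\rangle)/|x-c|$. Define
\begin{align*}
N&=|T|+\sup_{\sigma(x)\le\delta_*}\sigma(x)^\eps\min\{1,q(x)\}\,,&\kappa&=(2N)^{1/\eps}&&\text{if }k=0\,,\\
N&=|T|+\sup_{\kappa\le\sigma(x)\le\delta_*}\sigma(x)^\eps q(x)\,,&\kappa&=|T|^{3/\eps}&&\text{if }k\ge1\,.
\end{align*}
Then $N$ is finite. If $k=0$, then $N$ and $E$ tend to zero with $|T|$, by uniform continuity. So $\kappa$ is small in both cases. We claim that $\langle x\rangle$ is steady when $\kappa\le\sigma(x)\le\delta_*$, and that
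\begin{equation}\label{cutoff}
D(\langle x\rangle)\le3N\max\{\sigma(x),\kappa\}^{1/\ell_c-\eps}\qquad\text{whenever }\sigma(x)\le\delta_*\,.
\end{equation}
For $\sigma(x)\ge\kappa$, this follows from the definitions. For $\sigma(x)<\kappa$, compare $x$ with the point $y$ on the same side of $c$ such that $\sigma(y)=\kappa$. Monotonicity gives $|\langle x\rangle(s)|\le|\langle y\rangle(s)|$. If $k=0$, we get $D(\langle x\rangle)\le\frac32\kappa^{1/\ell_c}=3N\kappa^{1/\ell_c-\eps}$. If $k\ge1$, the induction hypothesis gives $D(\langle x\rangle)\le C\kappa^{1/\ell_c-\eps/2}\le|T|\kappa^{1/\ell_c-\eps}$.

\smallskip
{\bf Step 1:} We bound $\xi(I)$ by following the orbit of an open interval $I$. Fix $r_0>0$ so small that Proposition~\ref{fixed} applies within distance $2\Lambda r_0$ of $\PP$. Starting from $j=0$, use the first applicable rule:
\begin{itemize}
\item[(i)] If $|I_j|\ge(r_0/2)\,\dist(I_j,\CC)$, stop at $j$.
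\item[(ii)] If $I_j\subset B(p,r_0)$ with $p\in\PP$, let $I_{j+m}$ be the first iterate not contained in this ball. If $I_{j+m}$ meets $B(p,r_0/\Lambda)$, stop at $j$. Otherwise move to $j+m$.
\item[(iii)] Move to $j+1$.
\end{itemize}
The process stops at some time $n$, and $I$ lies in an $n$-cylinder. By Proposition~\ref{orbits}(a,b), it makes $O(|I|^{-0})$ moves, and $|I_j|\ge|I|^{1/\gamma}/C$ throughout. Call $j\le n$ \emph{critical} if $I_j\subset U(\delta_*)$, and then put $\sigma_j=\sup_{I_j}\sigma$. We claim that
\begin{equation}\label{orbit}
\xi(I)\le\Theta(I):=C_1N\sum_{j\text{ critical}}\sigma_j^{-\eps}+C_2E|I|^{-\eps}\,,
\end{equation}
with $C_1$ \emph{independent of} $\delta_*$, provided that
\begin{equation}\label{proviso}
\Theta(I)\le1/2\quad\text{if }k=0\,,\qquad\qquad|I|\ge\kappa^2\text{ and all }\sigma_j\ge\kappa\quad\text{if }k\ge1\,.
\end{equation}
For $k=0$ and large $C_1$, condition \eqref{proviso} implies $\sigma_j\ge2^{\bar\ell}\kappa$.

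We first treat the moves. At a noncritical move (iii), the interval $I_j(s)$ stays at a definite distance from $\CC_s\cup\PP_s$. So $\log(|I_{j+1}(s)|/|I_j(s)|)$ is a function of $s$ and of the endpoints of $I_j(s)$, with bounded derivatives. By \eqref{chain},
$$\xi(I_j)\le\xi(I_{j+1})+CE\,.$$
At a move (ii), the ratio $|I_j(s)|/|I_{j+m}(s)|$ is the mean of $(g_s^m)'$ over $I_{j+m}(s)$, and $|I_j|\le Ca_m$. Proposition~\ref{fixed} and \eqref{chain} give
$$\xi(I_j)\le\xi(I_{j+m})+E\cdot O(|I_j|^{-0})\,.$$
At a critical move, let $y$ and $z$ be the endpoints of $I_j$. The intervals $\langle y\rangle$ and $\langle z\rangle$ are steady, with lengths comparable to $\sigma_j^{1/\ell_c}$. If $u_1(s)$ and $u_2(s)$ are the logarithms of their lengths, then
$$\log\frac{|I_{j+1}(s)|}{|I_j(s)|}=\log\int_0^1\bigl|f_s'\bigl(c(s)\pm((1-\vartheta)e^{u_1}+\vartheta e^{u_2})\bigr)\bigr|\,d\vartheta\,.$$
By (D2), $|f_s'(c\pm u)|$ is $u^{\ell_c(s)-1}$ times a smooth positive function. So the first derivatives of the right-hand side in $u_1,u_2$ are bounded independently of $\delta_*$, and its other derivatives grow at most polynomially in $|u_1|+|u_2|$. By \eqref{chain}--\eqref{cutoff},
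$$\xi(I_j)\le\xi(I_{j+1})+CN\sigma_j^{-\eps}+|T|\,O(|I_j|^{-0})\,.$$

We next treat the last interval. Suppose that we stopped by rule (i). If $n$ is not critical, then $|I_n|$ is bounded below, and $D(I_n)\le2E\le CE|I_n|$. If $n$ is critical, then $|I_n|\asymp\sigma_n^{1/\ell_c}$. One endpoint may now be extremely close to $c$, but \eqref{cutoff} covers this case and gives
$$D(I_n)\le D(\langle y\rangle)+D(\langle z\rangle)\le CN\sigma_n^{-\eps}|I_n|\,.$$

Suppose that we stopped by rule (ii). Then each component of $I_n\setminus\{p\}$ contains a fundamental domain of $g$. Cut it into consecutive fundamental domains, joining any remainder to its neighbour. The pieces have the form $P_m=g^m(Q_m)$ for distinct $m$, where $Q_m$ has definite length and lies in a fixed compact subset of $(0,u_0]$. Proposition~\ref{fixed} and \eqref{chain} give $|P_m|\asymp a_m$ and $D(P_m)\le CEa_m^{1-\eps'}$, for any $\eps'>0$ and short $T$. By H\"older's inequality,
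$$D(I_n)\le CE\Bigl(\sum|P_m|\Bigr)^{1-2\eps'}\Bigl(\sum a_m^{1/2}\Bigr)^{2\eps'}\le CE|I_n|^{1-2\eps'}\,.$$

In every case, \eqref{proviso} makes $I_n$ steady if $C_1$ and $C_2$ are large. So \eqref{convert} bounds $\xi(I_n)$. Adding the contributions of the moves proves \eqref{orbit}.

\smallskip
{\bf Step 2:} We show that $N\le CE$ and then that $E\le C|T|$. Take $x$ in the supremum defining $N$, and let $K=f(\langle x\rangle)$, so that $|K|\asymp\sigma(x)$. Apply Proposition~\ref{orbits}(c) with $\beta=\eps/2$. If $\delta_*$ is small, then the critical times of $K$ satisfy $\sigma_j\ge\sigma(x)$. Summing over the scales $\delta=2^{-i}\delta_*\ge\sigma(x)$, we also get
\begin{equation}\label{gain}
\sum_{j\text{ critical}}\sigma_j^{-\eps}\le o(1)\sum_\delta(\delta/|K|)^{\eps/2}\delta^{-\eps}\le o(1)\,\sigma(x)^{-\eps}\,,
\end{equation}
where $o(1)\to0$ as $\delta_*\to0$. By (D2),
$$\log|\langle x\rangle(s)|=\frac{\log|K(s)|-b(s,|\langle x\rangle(s)|)}{\ell_c(s)}\,.$$
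Hence \eqref{orbit}, \eqref{chain} and \eqref{convert} give
$$q(x)\le2\Theta(K)+CE\sigma(x)^{-\eps}\,.$$
For $k\ge1$, condition \eqref{proviso} holds because $\sigma(x)\ge\kappa$. For $k=0$, the argument is valid whenever the right-hand side is at most $1$, so this side always bounds $\min\{1,q(x)\}$. With \eqref{gain}, we find $N\le o(1)N+CE$ in both cases. Since $C_1$ does not depend on $\delta_*$, we can fix $\delta_*$ so that $o(1)\le1/2$. Thus $N\le CE$.

Now let $I$ be any interval. Condition \eqref{proviso} holds if $T$ is short enough in terms of $|I|$. There are $O(|I|^{-0})$ critical times, and $\sigma_j\ge|I|^{\bar\ell/\gamma}/C$ for each of them. With $a=1+\bar\ell/\gamma$, we obtain
\begin{equation}\label{allI}
\xi(I)\le CE|I|^{-a\eps}\,,\qquad D(I)\le CE|I|^{1-a\eps}\,.
\end{equation}
We may assume $a\eps\le1/2$. For small $u>0$, choose a finite set of iterated preimages of $\CC$ which is $u$-dense for all parameters. Every $x$ lies at distance between $u$ and $3u$ from a point of this set, and that point moves smoothly. So \eqref{allI} gives $E\le C_u|T|+Cu^{1/2}E$ for short $T$. Fixing $u$ small, we get $E\le C|T|$.

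Therefore $\xi(I)\le C|T|\,|I|^{-a\eps}$ for all short enough $T\ni t$. The $k$th derivative of $\log|I(s)|$ is thus Lipschitz, and \eqref{key} holds almost everywhere at order $k+1$, since $\eps$ was arbitrary. This completes the induction.

\smallskip
{\bf Step 3:} We show that the induced transfer operators depend smoothly on $t$. Draw an arrow from $V_c$ to $V_{c'}$ if $F_0$ maps some $J_i\subset V_c$ onto $V_{c'}$. Let $X$ be the union of the closures of the $V_c$ in a closed irreducible class of this graph, and keep only the $J_i\subset X$. Let $G_i$ be the inverse of $F_0|_{J_i}$, and set
$$L_i(t)=|h_tJ_i|\,,\qquad\phi_i(t,y)=\log|F_t'(h_tG_iy)|\,.$$
We claim that, for all $k\ge1$ and $\eps>0$,
\begin{equation}\label{pot}
|\partial_t^k\phi_i(t,y)|\le C_{k,\eps}L_i(t)^{-\eps}\,.
\end{equation}
Put $x=h_tG_iy$, and split $\phi_i=\sum_{j<\tau_i}\log|f_t'(x_j)|$ into single terms with $x_j\notin B(\PP,r_0)$ and complete passages through $B(\PP,r_0)$. By Proposition~\ref{orbits}(b), there are $O(L_i^{-\eps})$ parts. By \eqref{koebe} and Propositions~\ref{orbits}(a) and~\ref{induce}(b), the distances $\dist(x_j,\CC)$ and the numbers $a_m$ of the passages are at least $L_i^{1/\gamma}/C$. We differentiate the single terms using (D2) and \eqref{key}, and the passages using Proposition~\ref{fixed}. This proves \eqref{pot}.

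Define a metric on $[0,1]$, compatible with the usual topology, by
$$d(x,y)=\sup_t|h_t(x)-h_t(y)|^{1/2}\,.$$
Let $\BB$ and $\widehat\BB$ be the spaces of $d$-Lipschitz functions on $X$ and on $[0,1]$. By \eqref{koebe}, the function $u(t)=\phi_i(t,y)-\phi_i(t,y')$ satisfies $|u|\le Cd(y,y')^2$. By \eqref{key}, each $t$ lies in an interval $T$ of length $L_i(t)^\eps/C$ on which $L_i$ varies by a factor at most $2$. On $T$ we use \eqref{pot} and the Landau--Kolmogorov inequality
$$\|u^{(k)}\|_\infty\le C\bigl(\|u\|_\infty^{1/2}\|u^{(2k)}\|_\infty^{1/2}+|T|^{-k}\|u\|_\infty\bigr)\,.$$
It follows that \eqref{pot} also holds for the $d$-Lipschitz norm of $\partial_t^k\phi_i(t,\cdot)$. Since $e^{-\phi_i}\asymp L_i$, we get
$$\|\partial_t^ke^{-\phi_i(t,\cdot)}\|_\BB\le C_kL_i(t)^{1-\eps_0/2}\,,\qquad k\ge0\,,$$
where $e^{-\phi_i}$ is extended by zero outside the domain of $G_i$. We have $\sup_tL_i(t)\to0$ as $i\to\infty$, so Proposition~\ref{induce}(c) shows that $\sum\tau_iL_i^{1-\eps_0/2}$ converges uniformly. By \eqref{koebe}, the maps $f_0^j\circ G_i$ with $j<\tau_i$ are uniformly $d$-Lipschitz. Hence
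$$\LL_tu=\sum_ie^{-\phi_i(t,\cdot)}\,u\circ G_i$$
is smooth in $t$ for the operator norm on $\BB$. So is the bilinear map
$$\widehat\BB\times\BB\to\BB\,,\qquad(\chi,u)\mapsto\LL_t(\chi^\tau u)\,,\qquad\text{where }\chi^\tau=\sum_{j<\tau}\chi\circ f_0^j\,.$$

\smallskip
{\bf Step 4:} We pass to the invariant measures. The operator $\LL_t$ is the transfer operator of $F_t$, transported by $h_t$. It preserves the measure $m_t=(h_t^{-1})_*{\rm Leb}$. The map $F_t$ is an irreducible Gibbs--Markov map with finitely many images, and the inverse branches of $F_0^n$ contract $d$ exponentially. The usual Doeblin--Fortet argument (see \cite{AD}) shows that $1$ is a simple isolated eigenvalue of $\LL_t$ on $\BB$, with a positive eigenfunction $\rho_t$. Normalise it by $m_t(\rho_t)=1$. By perturbation theory, the projection $u\mapsto\rho_t\,m_t(u)$ is smooth in $t$. Since $m_t(X)$ is smooth, so are $\rho_t\in\BB$ and $m_t\in\BB^*$.

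The inducing time is integrable, so $F_t$ generates an ergodic acip $\mu_t$ of $f_t$. The measure $\tilde\mu_t=(h_t^{-1})_*\mu_t$ is given by
$$\tilde\mu_t(\chi)=\frac{m_t(\LL_t(\chi^\tau\rho_t))}{m_t(\LL_t(\tau\rho_t))}\,,$$
and it is smooth in $t$ as an element of $\widehat\BB^*$. Almost every orbit enters $h_tV$, and then enters a closed class. So the measures obtained in this way are all the ergodic acips, and their basins cover almost everything. Each $\mu_t$ is equivalent to Lebesgue measure on the open set $h_t(\bigcup_i\bigcup_{j<\tau_i}f_0^jJ_i)$. Distinct ergodic acips give disjoint such sets, which proves the claim on supports.

By \eqref{key}, the map $t\mapsto h_t\in\widehat\BB$ is smooth. So $\int\psi\,d\mu_t=\tilde\mu_t(\psi\circ h_t)$ is smooth for smooth $\psi$, and
$$\partial_t^k\int\psi\,d\mu_t=\sum_{j=0}^k\binom kj(\partial_t^{k-j}\tilde\mu_t)\bigl(\partial_t^j(\psi\circ h_t)\bigr)\,.$$
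For $j<k$, the $\widehat\BB$-norm of $\partial_t^j(\psi\circ h_t)$ is $O(\|\psi\|_{C^k})$. For $j=k$ the supremum norm suffices, because $\tilde\mu_t$ is a probability measure. The sum is thus $O(\|\psi\|_{C^k})$, and the result for $\psi\in C^k$ follows by density.

Finally we prove \eqref{LRF}, writing a dot for the derivative at $t=0$. We have $\dot\LL u=-\LL(Au)$. Differentiating $m_t\LL_t=m_t$ and $\LL_t\rho_t=\rho_t$ gives
$$\dot m((\id-\LL)u)=-\int_XAu\,dx\,,\qquad(\id-\LL)\dot\rho=-\LL(A\rho)\,.$$
Thus $\int A\rho\,dx=0$, and $\dot\rho=-\RR(A\rho)$ up to a multiple of $\rho$. As $\int\Psi\rho\,dx=0$, we get
$$\partial_t\,m_t(\LL_t(\Psi\rho_t))\big|_{t=0}=-\int_X\bigl[A\,\RR(\Psi\rho)+A\Psi\rho+\Psi\,\RR(A\rho)\bigr]\,dx\,.$$
Dividing by $\int\tau\rho\,dx$ gives the derivative of $\tilde\mu_t(\psi)$. The derivative of $\psi\circ h_t$ contributes $\int\psi'w\,d\mu_0$.
\end{proof}

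\appendix

\section{Proof of Propositions~\ref{fixed}, \ref{orbits} and~\ref{induce}}\label{proofs}

\begin{proof}[Proof of Proposition~\ref{fixed}]
If $\alpha\equiv0$, then $g_t$ is a smooth contraction. By induction on the order, all derivatives of $g_t^m(y)$ are bounded. The claim follows, since $\log(g_t^m)'$ is a sum of $m$ terms.

Let $\alpha>0$ (compare \cite{Ko} for the first derivatives). In the coordinate $z=u^{-\alpha}$, the map $g_t$ becomes $z\mapsto z+\omega(t)+e(t,z)$, with $\omega=\alpha e^{b(t,0)}>0$ and $\partial_t^i\partial_z^je=O(z^{-1/2-j})$. Its iterates satisfy $z_m\asymp1+m$. Let $\partial$ be a partial derivative in $(t,z_0)$ of positive order, and assume that the derivatives of $z_m$ of lower order are $O(1+m)$. The chain rule gives
$$\partial z_{m+1}=\bigl(1+O((1+m)^{-3/2})\bigr)\,\partial z_m+O(1)\,,$$
so that $\partial z_m=O(1+m)$. Hence all derivatives of $\log z_m$ of positive order are bounded. Also, $\log(1+\partial_ze(t,z_j))$ and all its derivatives are $O((1+j)^{-3/2})$. It remains to write
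$$\log(g_t^m)'(y)=-\Bigl(1+\frac1\alpha\Bigr)\log\frac{z_m}{z_0}+\sum_{j<m}\log\bigl(1+\partial_ze(t,z_j)\bigr)\,.\qedhere$$
\end{proof}

The rest of this appendix adapts arguments of \cite{BRSS,RS}. Let $B$ be an open interval disjoint from $\PP\cup\{0,1\}$. A \emph{child} of $B$ is a pullback $Y$ of order $n\ge1$ which is not full, while the pullback $Y^+\supset f(Y)$ of order $n-1$ is full. Since $f$ maps $\PP\cup\{0,1\}$ into $\PP$, a child has an endpoint in $\CC$, and $Y^+$ contains the corresponding critical value. If $Y$ is small, then $Y\subset U(\delta_Y)$, where $\delta_Y=C_0|Y^+|$ for a fixed $C_0\ge1$. If $B\subset U(C\delta)$, then $\delta_Y=o(\delta)$ by \eqref{BC}.

We shall use the following decomposition several times. Let $W$ be a pullback of order $n$ of an interval $B'\subset B$, and suppose that the pullback of $B$ containing $W$ is not full. Taking the last time at which fullness fails, we find $j<n$ such that $f^j(W)$ lies in a child $Y$ of $B$ of order $n-j$. So
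\begin{equation}\label{split}
\text{$W$ lies in a pullback $W''$ of $U(\delta_Y)$ of order $j$, and $(Y,W'')$ determines $W$.}
\end{equation}
(Pullbacks are always counted together with their orders.)

\begin{lemma}[Dynamics away from $\CC$]\label{outside}
Let $\delta,r>0$ and $1\le q<1/\bar\alpha$. There are $C$, $\lambda>1$ and $\eps_1>0$ with the following properties.
\begin{itemize}
\item[(a)] For almost every $x$, if $x_0,\dots,x_{n-1}\notin U(\delta)$ and $\nu$ of these points lie outside $B(\PP,r)$, then $|(f^n)'(x)|\ge\lambda^\nu/C$.
\item[(b)] If $e\ge0$ is the first entry time to a set containing $U(\delta)$, then $\int(e^q+|(f^e)'|^{\eps_1})\,dx\le C$.
\end{itemize}
\end{lemma}

\begin{proof}
Call an $n_1$-cylinder a \emph{hole} if it is adjacent to $\CC$, and an \emph{end} if it is adjacent to $\PP\cup\{0,1\}$. Take $n_1$ so large that the holes lie in $U(\delta)$ and the ends are much shorter than $r$. Every $n_1$-cylinder other than a hole is mapped onto an $(n_1-1)$-cylinder, so $f$ is Markov outside the holes. There, let $H$ be the map which sends a point to its first positive iterate outside the ends.

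A branch of $H^k$ maps onto an $n_1$-cylinder $Z$ which is not an end. Its inverse extends to a definite neighbourhood of $Z$. Otherwise, a child of this neighbourhood would contain a whole hole, mapped monotonically into a short interval next to $Z$, contrary to \eqref{small}. So the $H^k$ have uniformly bounded distortion. Their domains lie in $k$-cylinders, and hence $|(H^k)'|$ grows exponentially. This gives (a), even for orbits which only avoid the holes: indeed $|f'|\ge1$ near $\PP$, and each step of $H$ has at most two points outside $B(\PP,r)$.

Every $n_1$-cylinder leads to a hole. By bounded distortion, the domain $E_k$ of $H^k$ has exponentially small measure. The map $H$ has boundedly many branches of each duration $m$, with lengths comparable to one of the $a_m$. We have $\sum m^qa_m<\infty$ and $\sum a_m^{1/2}<\infty$. So the $q$th power of the duration of the $k$th step has integral $O(|E_{k-1}|)$, and $\int_{E_k}|(H^k)'|^{1/2}\le C^k$. The inequalities of Minkowski and H\"older now give (b) for the entry time to the holes. An earlier entry has a smaller derivative, up to a constant, by (a).
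\end{proof}

Call a union $V$ of open intervals $V_c\ni c$ \emph{$\delta$-nice} if each $y\in\partial V$ satisfies $\delta<\sigma(y)<2\delta$, and the orbit of $f(y)$ stays at positive distance from $U(4\delta)$. Two pullbacks of such a set are nested or disjoint. If $V$ is $\delta$-nice for $f_0$, then $h_tV$ is $\delta$-nice for $f_t$ when $t$ is small.

\begin{lemma}[Nice sets and their children]\label{nice}
For small $\delta$, there exist $\delta$-nice sets. For each $\beta>0$, the children of any $\delta$-nice set satisfy $\sum_Y(\delta_Y/\delta)^\beta=o(1)$.
\end{lemma}

\begin{proof}
Let $O_n(\delta)$ be the open set of points which enter $U(\delta)$ by time $n$. We show by induction that each component $P$ of $O_n(\delta)$ lies in a pullback of $U(2\delta)$. If $P$ misses $U(\delta)$, then $f$ maps it diffeomorphically into $O_{n-1}(\delta)$. If $P\supset U_c(\delta)$, then $f$ maps each component of $(P\cap U_c(2\delta))\setminus U_c(\delta)$ into $O_{n-1}(\delta)$, within distance $O(\delta)$ of a critical value. This image has length $o(\delta)$ by \eqref{BC}, so $P\subset U_c(3\delta/2)$. This completes the induction.

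In particular, a compact interval in $\bigcup_nO_n(5\delta)$ within distance $O(\delta)$ of a critical value has length $o(\delta)$. On each side of $c$ we can therefore find $y$ with $\delta<\sigma(y)<2\delta$ such that the orbit of $f(y)$ avoids $U(5\delta)$. These points bound a $\delta$-nice set.

Now let $V$ be $\delta$-nice. We claim that a pullback $W\subset V_c$ of $V$ of positive order has definite space in $V_c$. Let $m\ge1$ be the first time with $f^m(W)\subset V$. The pullback of $U(4\delta)$ of order $m-1$ containing $f(W)$ is full, since the children of $U(4\delta)$ lie in $V$. It misses $f(\partial V)$. By \eqref{koebe}, $\dist(f(W),f(\partial V))\ge|f(W)|/C$. The claim follows, since $|W|=o(|V_c|)$ by \eqref{BC} and $f$ has bounded distortion near each endpoint of $V_c$.

List the children $Y_1,Y_2,\dots$ on a given side of a given point of $\CC$ by increasing order. The $Y_i^+$ are nested. Under the iterate which maps $Y_i^+$ onto a component of $V$, the claim applies to the image of $Y_{i+1}^+$. So $Y_{i+1}^+$ has definite space in $Y_i^+$. The lengths $|Y_i^+|$ thus decrease geometrically, and $|Y_1^+|=o(\delta)$.
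\end{proof}

\begin{proof}[Proof of Proposition~\ref{orbits}(c)]
Let $Z_n(\delta)$ be the sum of $(|W|/\delta)^\beta$ over the pullbacks $W$ of $U(\delta)$ of order at most $n$ whose closure contains a critical value. For small $\delta$ we have $Z_0(\delta)=0$. Take a $\delta$-nice set $V$. If the pullback of $V$ containing $W$ is full, then it is $Y^+$ for a child $Y$ of $V$. Otherwise \eqref{split} applies. So
$$Z_n(\delta)\le\sum_Y(\delta_Y/\delta)^\beta\bigl(1+Z_{n-1}(\delta_Y)\bigr)\,.$$
By Lemma~\ref{nice} and induction, $\sup_nZ_n(\delta)=o(1)$. Each time counted in (c) contributes at least $(|K|/\delta)^\beta$ to this sum.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{orbits}(a)]
Fix a large $R$ and then a small $\delta_1$. Suppose first that $I_n\subset U_c(\delta_1)$. Put
$$\delta=\sup_{I_n}\sigma\,,\qquad\vartheta=|I_n|/|U_c(\delta)|\,,\qquad Q(I,n)=|I|/(\vartheta\delta)^\gamma\,.$$
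Note that $\vartheta\delta\asymp|I_{n+1}|$ if $c\notin I_n$. We show that $Q$ is bounded. Let $W$ be the pullback of $U_c(R\delta)$ of order $n$ containing $I$. We use \eqref{koebe} in each of three cases.
\begin{enumerate}
\item If $W$ is not full, then some $I_j$ with $j<n$ lies in a child $Y\subset U(\delta)$ of $U_c(R\delta)$, and $|I_{j+1}|\le C\vartheta|Y^+|=o(\vartheta\delta)$. So $Q(I,n)\le Q(I,j)$.
\item If $W$ is full and $R\delta\le\delta_1$, then $|I|\le C\vartheta R^{-1/\bar\ell}|W|$. Since $\gamma<1/\bar\ell$ and $R$ is large, $Q(I,n)\le Q(W,n)$.
\item If $W$ is full and $R\delta>\delta_1$, then $|I|\le C\vartheta$, and $Q(I,n)\le C(R/\delta_1)^\gamma$.
\end{enumerate}
Case (1) lowers $n$, and case (2) multiplies $\delta$ by $R$. So we reach case (3) after finitely many reductions.

In general, we may assume by \eqref{small} that all $I_j$ are so short that those meeting $U(\delta_1/2)$ lie in $U(\delta_1)$. Let $j<n$ be the last such time. Then $|I|\le C|I_{j+1}|^\gamma$, and $|I_{j+1}|\le C|I_n|$ by Lemma~\ref{outside}(a). If there is no such time, that lemma gives $|I|\le C|I_n|$.
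\end{proof}

We next define the induced map. Let $V$ be $\delta_1$-nice and $\widehat V$ be $4\delta_1$-nice, for a small $\delta_1$. For $x\in V$, let $\tau(x)\le\infty$ be the least $n\ge1$ such that $x_n\in V$ and $x$ lies in a full pullback of $\widehat V$ of order $n$. Since pullbacks of $V$ are nested or disjoint, $\{\tau<\infty\}$ is a disjoint union of full pullbacks $J_i$ of $V$, on which $\tau$ is constant. If $J_i\subset V_c$, then $|J_i|=o(|V_c|)$ by \eqref{BC}. By \eqref{koebe}, the map $F=f^\tau$ expands by at least $2$ once each $V_c$ is rescaled to unit length. So $F$ has the properties in Proposition~\ref{induce}(b). Call a pullback of order $n\ge0$ \emph{bad} if it contains a point $x\in V$ with $\tau(x)>n$.

\begin{lemma}[Bad pullbacks]\label{bad}
Let $\beta>0$. If $\delta_1$ is small enough, then the bad pullbacks of $V$ satisfy $\sum_W|W|^\beta\le C$.
\end{lemma}

\begin{proof}
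Consider only pullbacks of order at most $n_*$. Let $\Xi^*$ and $\Xi(\delta)$ be the sums of $|W|^\beta$ over the bad pullbacks of $V$ and of $U(\delta)$. Put $\beta'=\beta\gamma/\bar\ell$ and
$$\Gamma=\sup_{\delta\le\delta_1}(\delta/\delta_1)^{-\beta'}\,\Xi(\delta)\,,$$
which is finite by Proposition~\ref{orbits}(a). If $W$ is a bad pullback of $V$ of positive order, then the pullback of $\widehat V$ containing it is not full. By \eqref{split} and Lemma~\ref{nice},
$$\Xi^*\le\#\CC+\sum_{Y\text{ child of }\widehat V}\Xi(\delta_Y)\le\#\CC+o(1)\Gamma\,.$$
Let $R$ be large. For $\delta>\delta_1/R$ we use $\Xi(\delta)\le\Xi^*$. For $\delta\le\delta_1/R$, take an $R\delta$-nice set $V'$, and separate the terms according to whether the corresponding pullback of $V'$ is full. By \eqref{koebe} and \eqref{split},
$$\Xi(\delta)\le(CR^{-1/\bar\ell})^\beta\,\Xi(R\delta)+\sum_{Y\text{ child of }V'}\Xi(\delta_Y)\le\bigl((CR^{-1/\bar\ell})^\beta+o(1)\bigr)R^{\beta'}\,\Gamma\,(\delta/\delta_1)^{\beta'}\,.$$
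Choosing $R$ and then $\delta_1$, we get $\Gamma\le C+\Gamma/2$. So $\Gamma$ and $\Xi^*$ are bounded independently of $n_*$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{orbits}(b)]
Take $V$ from Lemma~\ref{bad}, with exponent $\beta\gamma/2$. Call $j$ a visit if $I_j\subset V$. After discarding boundedly many final times, all $I_j$ are short. Then $I_j$ misses $U(\delta_1/2)$ unless $j$ is a visit, and $I_j$ misses $B(\PP,r/2)$ at the times we are counting. By (a), $|I_j|\ge|I|^{1/\gamma}/C$. Lemma~\ref{outside}(a) shows that each stretch without visits contains $O(\log(2/|I|))$ of the times we are counting.

Up to the last visit, no $I_j$ meets $\partial V$. So, from the first visit to the last, all points of $I$ follow the same branches of $F$. By expansion, $F$ is applied $O(\log(2/|I|))$ times. Let $j$ be one of the times at which such an application starts. The visits before it ends give distinct bad pullbacks containing $I_j$, so there are $O(|I_j|^{-\beta\gamma/2})=O(|I|^{-\beta/2})$ of them. The product of the three bounds is $O(|I|^{-\beta})$.
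\end{proof}

\begin{proof}[Proof of Proposition~\ref{induce}]
Choose $q<1/\bar\alpha$ and $q_1$ with $1<q_1<\gamma q$, and put $\beta=\min\{1/2,\,1/q_1-1/(\gamma q)\}$. Take $V$ and $\widehat V$ for $f_0$ as in Lemma~\ref{bad}. For small $t$, their images under $h_t$ are nice, and they define an induced map with branches $h_tJ_i$ and the same times $\tau_i$. We have already checked (b). We now fix $t$ and omit it.

By Proposition~\ref{orbits}(a) and the maximum principle, every inverse branch $g$ of an iterate satisfies $|g(\Omega)|\le C|\Omega|^\gamma$ for all measurable $\Omega$. Indeed, $\int_\Omega|g'|$ is bounded, up to a constant, by the integral over the two end intervals of length $|\Omega|$ of the domain.

Let $e$ be the first entry time to $V$. On a bad pullback $W$ of $V$ of order $n$, put $e_W=1+e\circ f^{n+1}$ and $\Delta_W=|(f^e)'|\circ f^{n+1}$. The map $f^{n+1}$ has at most two branches on $W$. So Lemma~\ref{outside}(b) gives
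$$|\{x\in W:e_W>u\}|\le\min\{|W|,Cu^{-\gamma q}\}\,,\qquad|\{x\in W:\Delta_W>u\}|\le Cu^{-\gamma\eps_1}\,.$$
The first bound implies $\|1_We_W\|_{q_1}\le C|W|^\beta$. Splitting the orbit at its visits to $V$, we see that $\tau\le\sum_W1_We_W$ almost everywhere. So $\|\tau\|_{q_1}\le C$ by Lemma~\ref{bad}. With Lemma~\ref{outside}(b), this proves (a).

If $W$ corresponds to the last visit before $\tau(x)$, then $|F'(x)|=|(f^{n+1})'(x)|\,\Delta_W(x)$. Since $\int_W|(f^{n+1})'|\le2$, H\"older's inequality gives, for small $\eps$,
$$\int_W\bigl(|(f^{n+1})'|\Delta_W\bigr)^\eps\le|W|^{1/2}\Bigl(\int_W|(f^{n+1})'|^{4\eps}\Bigr)^{1/4}\Bigl(\int_W\Delta_W^{4\eps}\Bigr)^{1/4}\le C|W|^{1/2}\,.$$
Summing over $W$, we get $\int|F'|^\eps\le C$. Hence $\int\tau|F'|^{\eps_0}\le C$ for $\eps_0=\eps(1-1/q_1)$. This is (c), because $|F'|\asymp1/|J_i|$ on $J_i$.
\end{proof}

\section{Proof of Proposition~\ref{LD} and Corollary~\ref{CE}}\label{uniform}

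The estimates \eqref{small} and \eqref{koebe}, and the description of children, hold for every deformation, since they do not use \eqref{BC}.

\begin{proof}[Proof of Proposition~\ref{LD}]
Let $\mathcal K(\delta)$ be the infimum of $|(f_t^{n+1})'(v)|$ over all $t$, $n$ and critical values $v$ with $f_t^n(v)\in U(\delta)$. The hypotheses give $\mathcal K(\delta)\to\infty$ as $\delta\to0$. Let $R$ be large and $R\delta$ be small, and assume that $\mathcal K:=\mathcal K(R\delta)$ is much larger than $R$. We show that every pullback $W$ of $U_c(\delta)$ within distance $\delta$ of a critical value $v$ satisfies
\begin{equation}\label{quant}
|W|\le C\delta\max\{R/\mathcal K,\,R^{-1/\bar\ell}\}\,.
\end{equation}
This implies \eqref{BC}.

Consider first a full pullback of $U_c(R\delta)$, of order $m$, which contains a critical value $v'$. Then $|(f^m)'(v')|\ge\mathcal K\cdot(R\delta)^{1/\ell_c-1}/C$. By \eqref{koebe} and the maximum principle, this bound persists on the convex hull of $v'$ and the corresponding pullback of $U_c(\delta)$. So this hull has length at most $CR\delta/\mathcal K$.

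We now use induction on the order of $W$. For small $\delta$, order $0$ does not occur. Let $\widehat W\supset W$ be the pullback of $U_c(R\delta)$. If $\widehat W$ is not full, then some earlier iterate $f^j(W)$ lies in a child of $U_c(R\delta)$. By the hull estimate, $f^j(W)\subset U(CR\delta/\mathcal K)\subset U(\delta)$, and the induction hypothesis applies. If $\widehat W$ is full and contains $v$, the hull estimate gives \eqref{quant} directly. If $\widehat W$ is full and misses $v$, then one component of $\widehat W\setminus W$ has length at most $\delta$, and \eqref{koebe} gives $|W|\le CR^{-1/\bar\ell}\delta$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{CE}]
Let $\CC_t$ be the critical set and $\PP_t$ the set of fixed endpoints. Conditions (D1)--(D3) hold for small $t$, with $\alpha\equiv0$. Condition (D4) holds because $f_0$ has no periodic attractors and no wandering intervals \cite{MS}. It remains to prove (D5) and \eqref{BC} for small $t$.

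\smallskip
{\bf Step 1:} We prove (D5), using two published results. By Ma\~n\'e's theorem \cite[\S III.5]{MS}, the map $f_0$ is uniformly expanding along orbit segments which avoid a given neighbourhood of $\CC_0$. This persists for small $t$. By \cite[Theorem C]{SV}, there is a neighbourhood $O$ of $\CC_0$ such that $S(f_0^{n+1})(x)<0$ whenever $f_0^n(x)\in O$. Put
$$Q_t(x,n)=\frac{S(f_t^n)(x)}{(f_t^n)'(x)^2}=\sum_{j<n}\frac{Sf_t(x_j)}{(f_t^{n-j})'(x_j)^2}\,.$$
Cutting the orbit after its last visit to $O$, we find that $Q_0\le C_3$ for some $C_3>0$.

Choose a neighbourhood $O'$ of $\CC_0$ on which $Sf_t\le-C_3-2$ for small $t$. Along segments outside $O'$, the terms of $Q_t$ decay exponentially in $n-j$. So, by continuity, $Q_t\le C_3+1$ on these segments for small $t$. If such a segment is followed by $x_n\in O'$, then
$$Q_t(x,n+1)=\frac{Q_t(x,n)+Sf_t(x_n)}{f_t'(x_n)^2}<0\,.$$
Cutting an arbitrary orbit after each visit to $O'$, we obtain $Q_t\le C_3+1$.

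\smallskip
{\bf Step 2:} We establish two properties of $f=f_0$. Let $|(f^n)'(v)|\ge\lambda^n/C$ with $\lambda>1$. If $f^n(v)\in U(\delta)$, then $\lambda^n\le C\Lambda^n\delta^{1/2}$, so $n\ge|\log\delta|/C$. Thus $\mathcal K(\delta)$ is at least a negative power of $\delta$. Taking for $R$ a small negative power of $\delta$ in \eqref{quant}, we find $\eta_0>0$ such that the pullbacks of $U(\delta)$ satisfy
\begin{equation}\label{poly}
\dist(W,v)\le\delta\quad\Longrightarrow\quad|W|\le C\delta^{1+\eta_0}\,.
\end{equation}

The second property is exponential shrinking (see \cite{NP} for the $S$-unimodal case). There are $r_1>0$ and $\lambda_1>1$ such that, for every interval $P$ and every $n$,
\begin{equation}\label{shrink}
|f^n(P)|\le4r_1\quad\Longrightarrow\quad|P|\le C\lambda_1^{-n}\,.
\end{equation}
To see this, repeat the proof of Proposition~\ref{orbits}(a) with $\zeta^nQ(I,n)$ in place of $Q(I,n)$, for $\zeta>1$ close to $1$. In case (1), the derivative bound from the proof of Proposition~\ref{LD} gives $|I_{j+1}|\le CR\lambda^{-(n-j)}\vartheta\delta$, with $n-j$ large. This absorbs the factor $\zeta^{n-j}$. Case (2) is unchanged.

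In case (3), we have $Q(I,n)\le CR^\gamma|W'|/\delta_1^\gamma$, where $W'\supset I$ is the pullback of $U_c(\delta_1)$. Let $j<n$ be the last time at which $f^j(W')$ meets $U(\delta_1/2)$. Then $|f^{j+1}(W')|$ is $o(\delta_1)$ by \eqref{poly}, and it is exponentially small in $n-j$ by Lemma~\ref{outside}(a). So $\zeta^nQ(I,n)\le\zeta^jQ(W',j)$ if $\zeta$ is close enough to $1$. If there is no such $j$, that lemma bounds $\zeta^nQ(I,n)$. Concluding as before, we find that $n$-cylinders are exponentially short.

To pass to arbitrary intervals, fix a large $L$. No critical orbit hits $\CC$, so among sufficiently short iterates of $P$, those which meet $\CC$ are at least $L$ steps apart. If $f^{i+1}(P),\dots,f^n(P)$ are short, then $f^i(P)$ meets at most $C2^{(n-i)/L}$ of the $(n-i)$-cylinders. Its length is then exponentially small in $n-i$. For bounded $n-i$, it is short if $r_1$ is small. Downward induction on $i$ gives \eqref{shrink}.

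\smallskip
{\bf Step 3:} We show that, for each $\eta>0$ and small enough $t$, the conjugacy $h=h_t$ satisfies
\begin{equation}\label{holder}
|h(I)|\le C|I|^{1-\eta}
\end{equation}
for all intervals $I$ in a given compact subset of $(0,1)$. The counting of good times below follows the idea of \cite{NP}. Orbits from this compact set stay away from $\{0,1\}$, and we decrease $r_1$ accordingly.

Let $|I|<r_1$ and $x\in I$. Let $n$ be the first time with $|I_n|\ge r_1$, so that $n\le C\log(2/|I|)$. For $i\le j<n$, let $P_i^j(r)$ be the component of $f^{-(j-i)}B(x_j,r)$ containing $x_i$. Given a large $M$, call $j$ \emph{good} if at most $M$ of the intervals $P_i^j(2r_1)$, $i<j$, meet $\CC$.

Put $d_i=\sup_{y\in I_i}\dist(y,\CC)$. Since $|I_{i+1}|\le Cd_i|I_i|$ and $|I_n|\ge|I|$, we have $\sum_{i<n}|\log d_i|\le Cn$. If $P_i^j(2r_1)$ meets $\CC$, then $d_i\le C\lambda_1^{-(j-i)}$ by \eqref{shrink}. For given $i$, this happens for $O(1+|\log d_i|)$ values of $j$. So all but $Cn/M$ times are good.

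Let $j$ be good, and write $P_i(r)=P_i^j(r)$. For $r\le r_1$, the orbit of $P_i(2r)$ consists of at most $M$ critical steps and $M+1$ diffeomorphic stretches. Pulling back through each of them preserves the definite space of $P_i(r)$ in $P_i(2r)$. So the stretches have bounded distortion on the smaller intervals. At a critical step we use $\sup_P|f'|\le C|f(P)|/|P|$. This gives the standard bound
\begin{equation}\label{degree}
\sup_{P_i(r)}|(f^{j-i})'|\le C_M\,r/|P_i(r)|\,.
\end{equation}
It implies that $|P_i(r)|\ge(r/r')|P_i(r')|/C_M$ for $r\le r'\le r_1$. It also implies that $P_i(r/2)$ lies at distance at least $|P_i(r)|/C_M$ from $\partial P_i(r)$.

Suppose that $P_i(r/2)$ and $P_i(2r')$ contain the same critical points for every $i<j$, and let $\ell$ be the product of their orders. Up to constants, the ratio $|P_i(r)|/|P_i(r')|$ is preserved on the stretches. It is raised to the power $1/\ell_c$ on pulling back through $c$, because the critical value lies well inside both intervals. Hence
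$$|P_0(r)|/|P_0(r')|\asymp_M(r/r')^{1/\ell}\,.$$
The same estimate holds for the images under $h$ if $r\ge100\|h-\id\|_\infty$. Indeed, they are obtained from nearly the same balls by pulling back under $f_t$, through critical points of the same orders. The set of critical points met changes at no more than $M$ radii. Near these radii we use \eqref{degree} for $f$, and inclusion of intervals for $f_t$. Thus
\begin{equation}\label{block}
\frac{|hP_0^j(r)|}{|hP_0^j(r_1)|}\le C_M\frac{|P_0^j(r)|}{|P_0^j(r_1)|}\,,\qquad100\|h-\id\|_\infty\le r\le r_1\,.
\end{equation}

Let $L$ be large. Choose a residue class modulo $L$ with at most $Cn/(ML)$ times that are not good. Let $j<j'$ be consecutive good times in this class, and write $P^j=P_0^j(r_1)$. The length $r$ of $P_j^{j'}(r_1)$ lies between $r_1\Lambda^{-(j'-j)}$ and $r_1$. By \eqref{degree}, this interval contains $B(x_j,r/C_M)$. So $P^{j'}\subset P_0^j(r)$, with comparable lengths. Therefore
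$$\frac{|hP^{j'}|}{|hP^j|}\le1\le C_M\Lambda^{j'-j}\frac{|P^{j'}|}{|P^j|}\,.$$
If $j'-j=L$ and $t$ is small in terms of $L$, then \eqref{block} gives the resulting inequality without the factor $\Lambda^{j'-j}$.

For the first good time $j$ of the class, $|P^j|\ge r_1\Lambda^{-j}$. For the last one, $I\subset P^j$, and $|P^j|\le C_M\Lambda^{n-j}|I|$ by \eqref{degree}. Multiplying all these inequalities, we get
$$|h(I)|\le C_M^{\,n/L+2}\,\Lambda^{Cn/M+2L}\,|I|\,.$$
(If the class has no good time, this follows from $|I|\ge r_1\Lambda^{-n}$.) Taking $M$ large, then $L$ large, and then $t$ small proves \eqref{holder}.

\smallskip
{\bf Step 4:} We conclude. By \eqref{holder} with $\eta=1/2$, the maps $f_t$ satisfy \eqref{shrink} on compact subsets of $(0,1)$, with constants uniform for small $t$. Step 3 used only \eqref{shrink}, (D2) and (D5). So we may exchange the roles of $f_0$ and $f_t$, and \eqref{holder} also holds for $h_t^{-1}$.

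Let $W$ be a pullback of $U(\delta)$ for $f_t$, within distance $\delta$ of a critical value. Then $h_t^{-1}W$ lies in a pullback of $U(C\delta^{1-\eta})$ for $f_0$, within distance $C\delta^{1-\eta}$ of a critical value. By \eqref{poly} and \eqref{holder},
$$|W|\le C\delta^{(1-\eta)^2(1+\eta_0)}\,.$$
For small $\eta$ this is $o(\delta)$, uniformly for $t$ near $0$. So \eqref{BC} holds, and Theorem~\ref{main} applies.
\end{proof}

\end{document}
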